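\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{theorem}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{change}
\theorembodyfont{\sl}
\newtheorem{thm}[subsection]{Theorem.}
\newtheorem{lem}[subsection]{Lemma.}
\newtheorem{conj}[subsection]{Conjecture.}

\makeatletter
\newenvironment{eqn}{\refstepcounter{subsection}
$$}{\leqno{\rm(\thesubsection)}$$\global\@ignoretrue}
\makeatother

\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\bf Proof.}]}
{~\hspace{\fill}~$\square$\endtrivlist}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\rH}{{\rm H}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Counting hypersurface singularities\\ with given Milnor number}
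\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq2$ we determine the order of growth of the number of
topological types of isolated hypersurface singularities in $\cc^n$ with
Milnor number $\mu$: its logarithm lies between two positive constant
multiples of $\mu^{1-1/n}\log\mu$. The upper bound comes from the
discriminant of a pencil of hyperplane sections. The lower bound comes from
explicit polynomials, which are distinguished by a positive definite lattice
attached to the monodromy. We end with a conjecture on the components of the
$\mu$-constant stratum.
\end{abstract}

\section{Introduction}\label{sec1}

Fix an integer $n\geq2$. To a holomorphic germ
$f\colon(\cc^n,0)\to(\cc,0)$ with an isolated critical point we attach:
\begin{itemize}
\item its Milnor number $\mu(f)$;
\item the Milnor number $\nu(f)$ of its restriction to a general hyperplane
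through the origin;
\item its topological type, i.e., the homeomorphism class of the germ
$(\cc^n,f^{-1}(0),0)$.
\end{itemize}
The Milnor number depends only on the topological type. Let $\tau_n(\mu)$ be
the number of topological types with Milnor number $\mu$. This number is
finite, because $f$ is determined up to a change of coordinates by its jet of
order $\mu+1$, and polynomials of bounded degree have finitely many
topological types (see \cite{fukuda}). We determine how fast it grows.

\begin{thm}\label{main}
For every $n\geq2$ there are $c,C>0$ such that, for all sufficiently
large $\mu$:
\[
c\,\mu^{1-1/n}\log\mu\;\leq\;\log\tau_n(\mu)\;\leq\;C\,\mu^{1-1/n}\log\mu\,.
\]
\end{thm}

The exponent is explained by Teissier's inequality
$\nu(f)\leq\mu(f)^{1-1/n}$ and by the following sharper form of the upper
bound.

\begin{thm}\label{upper}
There is a constant $C$, depending only on $n$, such that for all
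$\mu,\nu\geq1$ the germs $f$ with $\mu(f)=\mu$ and $\nu(f)=\nu$ have at most
$(2\mu)^{C\nu}$ topological types.
\end{thm}

We know of no earlier determination of the order of $\log\tau_n(\mu)$, even
for $n=2$. The finiteness argument above takes place in a family with about
$\mu^n$ parameters, whereas Theorem~\ref{upper} behaves as if there were only
$O(\nu)$. Newton diagrams lead to the related problem, raised by Arnold
\cite{arnold}, of counting lattice polytopes of given volume $V$. There the
logarithm of the count has order $V^{(n-1)/(n+1)}$, by B\'ar\'any and Vershik
\cite{bv}, so the exponent is smaller than ours. The characteristic polynomial
of the monodromy sees very little of the growth in Theorem~\ref{main}: it is a
product of cyclotomic polynomials of total degree $\mu$, and there are only
$\exp(O(\sqrt\mu))$ of those \cite{bm}.

For the upper bound we view $f$ as a one-parameter deformation of a hyperplane
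section. Recovering the topology of $f$ from the discriminant of this
deformation is the method of polar curves of L\^e, Teissier and Gabrielov
\cite{le,teissier,gabrielov}. We use a simple form of L\^e's carrousel to
reduce to one loop, made of circular arcs and segments, in the value plane of
one polynomial. The pair is described by $O(\nu)$ real numbers, and a bound of
Milnor--Thom type then does the counting.

For the lower bound we insert about $d^{n-1}$ plane curve singularities,
chosen independently, into a germ of multiplicity $d$ and Milnor number about
$d^n$. The construction is in the spirit of the superisolated singularities of
Luengo \cite{luengo} and the series studied by Siersma \cite{siersma}. The
main point is to show that the topological type remembers the choices. For
this we use the definite form defined by the nilpotent part of the monodromy
of a plane curve, studied in \cite{dbm,quadratic}, together with the
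uniqueness of the orthogonal decomposition of a definite lattice.

\section{Preliminaries}\label{sec2}

Write the coordinates of $\cc^n$ as $(x,t)$ with $x\in\cc^{n-1}$, and suppose
that $f(\cdot,0)$ has an isolated critical point, with Milnor number $\nu$.
The polar curve $\{\partial f/\partial x=0\}$ is finite of degree $\nu$ over
the $t$-line. The critical values of $f(\cdot,t)$ on it, counted with
multiplicity, are Puiseux series $c_1(t),\ldots,c_\nu(t)$ of positive order.
The critical point of $f$ is isolated if and only if no $c_i$ is zero, and
then \cite[Chapitre II, Proposition 1.2]{teissier}:
\begin{eqn}\label{polar}
\sum_{i=1}^\nu\ord_t\,c_i=\mu(f)+\nu\,.
\end{eqn}
The Milnor numbers of the general linear sections of dimensions
$0,1,\ldots,n$ form a log-convex sequence beginning with $1$
\cite{minkowski}. In particular:
\begin{eqn}\label{logconvex}
\nu(f)\leq\mu(f)^{1-1/n}\,.
\end{eqn}
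For finite determinacy, versal unfoldings, the variation operator and the
Thom--Sebastiani theorem we refer to \cite{agv}.

Our first lemma puts all germs with Milnor number $\nu$ into a few linear
families of small dimension. The dimension count is the one used by Heintz and
Schnorr \cite{hs} to construct test sets.

\begin{lem}\label{slices}
For each $\nu\geq1$ there is a collection of at most $(\nu+2)^{n-1}$ affine
spaces $S$ of polynomials in $x\in\cc^{n-1}$ with the following properties.\\
(i) Each $S$ has dimension at most $\nu+n-1$, consists of polynomials of
degree at most $\nu+1$, and is stable under adding constants.\\
(ii) Every germ $(\cc^{n-1},0)\to(\cc,0)$ with Milnor number $\nu$ is right
equivalent to an element $g_0$ of one of the $S$, such that $S$ is a versal
unfolding of $g_0$.
\end{lem}
\begin{proof}
Let $\JJ=\mm^2/\mm^{\nu+2}$, viewed as a space of polynomials. A germ $g$ with
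Milnor number $\nu$ is right equivalent to each polynomial in the orbit of its
jet under coordinate changes. Let $J$ be its Jacobian ideal. We have
$\mm^{\nu+1}\subset\mm J$ and $\dim J/\mm J=n-1$, so the orbit has codimension
$\dim\mm^2/\mm J=\nu-1$ in $\JJ$.

Parametrise the affine subspaces $A\subset\JJ$ of dimension $\nu-1$ by an
irreducible variety $G$. The condition that $A$ meet the orbit of $g$
transversally at some point is constructible in $(g,A)$. For given $g$ it
holds on a nonempty open subset of $G$ in the classical topology, so it fails
on a subset of dimension less than $\dim G$. Put $r=\dim\JJ+1$. The tuples in
$G^r$ all of whose members fail for one and the same $g$ form a set of
dimension at most $\dim\JJ+r(\dim G-1)<r\dim G$. Take a tuple outside this
set, and add to each of its members $A$ the polynomials of degree at most $1$.
This gives the spaces $S$. If $A$ meets an orbit transversally at $g_0$, then
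the direction space of $S$ spans the Milnor algebra of $g_0$, so $S$ is
versal.
\end{proof}

\begin{lem}\label{count}
Let $Y\subset\rr^k\times\rr^m$ be a Boolean combination of sign conditions on
at most $r$ real polynomials of degree at most $D$, with $r,D\geq2$ and
$k\geq1$. The complement of the projection of $Y$ to $\rr^k$ has at most
$(rD)^{Ck}$ connected components, where $C$ depends only on $m$.
\end{lem}
\begin{proof}
Apply the projection operator of cylindrical decomposition
\cite[\S5.1, \S11.1]{bpr} to the last $m$ variables, one at a time. Each step
raises the number and the degrees of the polynomials to at most a fixed power
of their product, independently of the number of variables. We obtain
$r'$ polynomials on $\rr^k$ of degree at most $D'$, with
$r',D'\leq(rD)^{C'}$, such that each connected set on which their signs are
constant is contained in the projection of $Y$ or disjoint from it. The sign
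conditions on these polynomials have at most $(O(r'D'))^k$ connected
components in total \cite[Chapter 7]{bpr}.
\end{proof}

Let $S$ be as in Lemma~\ref{slices}. Let $U\subset S\times\rr_{>0}$ be the set
of $(g,\varepsilon)$ such that $0$ is a regular value of the restriction of
$g$ to the sphere $|x|=\varepsilon$. Let $U^\circ\subset U$ be the subset where
moreover $g$ has no critical point with value $0$ in the ball
$|x|\leq\varepsilon$. Both sets are open. Write $B\subset\cc^{n-1}$ and
$D\subset\cc$ for the closed unit ball and disc. For a smooth map of pairs
$u\colon(D,\partial D)\to(U,U^\circ)$, $u(t)=(g_t,\varepsilon_t)$, put:
\[
K_u=\{(x,t)\in\partial(B\times D):\ g_t(\varepsilon_tx)=0\}\,.
\]

\begin{lem}\label{isotopy}
The homeomorphism type of the pair $(\partial(B\times D),K_u)$ depends only on
the homotopy class of $u$ as a map of pairs.
\end{lem}
\begin{proof}
As $U$ and $U^\circ$ are open, we may take a homotopy $u_s$ to be smooth.
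Consider the function $g_{t,s}(\varepsilon_{t,s}x)$. Along its zero set it is
a submersion in the variable $x\in\partial B$ for all $t\in D$, and in the
variable $x\in B$ for all $t\in\partial D$. By a partition of unity we can
therefore add to $\partial/\partial s$ a vector field in the $x$-direction,
tangent to $\partial B$, so that on $\partial(B\times D)\times[0,1]$ the sum
is tangent to the zero set. Its flow gives the homeomorphism.
\end{proof}

We turn to the invariants needed for the lower bound. Let $h$ be a germ in $k$
variables, not necessarily with an isolated critical point, let $F_h$ be its
Milnor fibre, and let $T$ be the monodromy. For $\Phi\in\zz[T]$ we denote by
$M_\Phi(h)$ the submodule of $\rH_{k-1}(F_h,\zz)$ of elements killed by a
power of $\Phi(T)$. We always equip it with $T$ and with the intersection form
$\langle\,,\rangle$.

By Saeki's theorem \cite[Theorem 1]{saeki}, two germs $f,g$ with isolated
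critical points and the same topological type satisfy
$f=\psi\circ g\circ\varphi$ for germs of homeomorphisms $\varphi$ of
$(\cc^n,0)$ and $\psi$ of $(\cc,0)$. Thus $\varphi$ identifies the homology
groups of their Milnor fibres, and we get:
\begin{eqn}\label{invariance}
\parbox{0.84\textwidth}{for cyclotomic $\Phi$, the topological type of $f$
determines $M_\Phi(f)$, up to replacing $T$ by $T^{-1}$ and
$\langle\,,\rangle$ by its negative.}
\end{eqn}

\begin{lem}\label{localise}
Give the variables $\xi_1,\ldots,\xi_{k-1},z$ positive integer weights
$w_1,\ldots,w_{k-1},1$, all dividing $d$. Let $h=H+h'$, where $H$ is weighted
homogeneous of degree $d$ and all terms of $h'$ have larger degree. Assume
that $H$ has no critical point with $z=0$ other than the origin, and that the
hypersurface $H(\Xi,1)=0$ has a finite set $\Sigma$ of singular points. For
$p\in\Sigma$, let $h_p$ be the germ at $(p,0)$ of
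$h(z^{w_1}\Xi_1,\ldots,z^{w_{k-1}}\Xi_{k-1},z)$. If $\Phi$ and $T^d-1$
generate the unit ideal of $\zz[T]$, then there is a $T$-equivariant
orthogonal decomposition:
\[
M_\Phi(h)\cong\bigoplus_{p\in\Sigma}M_\Phi(h_p)\,.
\]
\end{lem}
\begin{proof}
Let $\beta$ be the weighted blow-up of the origin and $E$ its exceptional
divisor. The chart belonging to $z$ is smooth, has coordinates $(\Xi,z)$, and
contains $\Sigma\subset E$. Every chart is the quotient of $\cc^k$ by a cyclic
group of order dividing $d$. On this $\cc^k$ we have $h\circ\beta=t^d\sigma$,
where $t=0$ defines $E$, the function $\sigma$ is invariant, and $\sigma|_E$
is a dehomogenisation of $H$.

At a point of $E-\Sigma$ either $\sigma\neq0$, and we can absorb
$\sigma^{1/d}$ into $t$, or $t$ and $\sigma$ are part of a coordinate system
that diagonalises the stabiliser. In both cases the local monodromy is
represented by $t\mapsto e^{2\pi i/d}t$, which commutes with the stabiliser.
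So $T^d=1$ on the stalks, over $E-\Sigma$, of the complex $\Psi$ of nearby
cycles of $h\circ\beta$. Hence $T^d-1$ is nilpotent on
$\rH^\cdot_c(E-\Sigma,\Psi)$.

As $\beta$ is proper, $\rH^\cdot(F_h)=\rH^\cdot(E,\Psi)$. Restriction to the
stalks at $\Sigma$ is restriction to the disjoint open subsets
$F_{h_p}\subset F_h$. It follows that $T^d-1$ is nilpotent on the cohomology
of the pair $(F_h,\coprod F_{h_p})$, and then on its homology. Therefore
$\Phi(T)$ is invertible on the kernel and the cokernel of
$\bigoplus\rH_{k-1}(F_{h_p})\to\rH_{k-1}(F_h)$, and this map is bijective on
the elements killed by powers of $\Phi(T)$. It preserves intersection numbers
because it is induced by an open embedding.
\end{proof}

From now on $\Phi_{15}$ is the fifteenth cyclotomic polynomial and
$\Phi(T)=\Phi_{15}((-1)^nT)$. Two cyclotomic polynomials generate the unit
ideal unless the ratio of their indices is an integral power of a prime. So
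Lemma~\ref{localise} applies to both $\Phi_{15}$ and $\Phi$ when $d$ is prime
to $15$. This is the reason for the number $15$.

Given a module $M$ killed by a power of $\Phi(T)$, with a form
$\langle\,,\rangle$, let $M^\flat$ be the same group with the operator
$T^\flat=(-1)^nT$ and the form:
\[
\langle x,y\rangle^\flat=\langle(T-1)^{-1}(T^\flat-1)x,\,y\rangle\,.
\]
Here $T-1$ is invertible because $\Phi(1)=1$. This operation commutes with
orthogonal sums. Replacing $T$ by $T^{-1}$ inverts $T^\flat$ and changes
$\langle\,,\rangle^\flat$ at most by a sign.

\begin{lem}\label{stabilise}
Let $g$ be a germ in two variables with an isolated critical point, and let
$\wt g=g+v_1^2+\cdots+v_{n-2}^2$. Then
$M_\Phi(\wt g)^\flat\cong M_{\Phi_{15}}(g)$, up to a sign of the form that
depends only on $n$.
\end{lem}
\begin{proof}
The Thom--Sebastiani theorem identifies the two homology groups so that
$\wt T=(-1)^nT$ and $\wt\Var=\pm\Var$. The intersection form, as a map from
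homology to its dual, is $\pm\Var^{-1}(T-1)$. All signs depend only on the
number of variables. Comparing the two expressions gives the formula defining
$\langle\,,\rangle^\flat$.
\end{proof}

Now let $g$ be a germ in two variables, possibly non-reduced. We recall how an
embedded resolution describes its monodromy (see \cite[\S13]{en} or
\cite[\S3]{quadratic}). An exceptional curve of multiplicity $m$ contributes
to $F_g$ a cyclic cover of degree $m$ of that curve with discs removed. The
number of components of this cover is the greatest common divisor of $m$ and
the adjacent multiplicities. A crossing of two components of the total
transform with multiplicities $m,m'$ contributes $\gcd(m,m')$ annuli, permuted
cyclically. If $e$ is divisible by all multiplicities, the $e$-th power of the
monodromy is a product of Dehn twists, all in the same direction, with
$e\gcd(m,m')/(mm')$ twists in each such annulus. Thus $N=(T^e-1)/e$ is
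independent of $e$, and:
\begin{eqn}\label{twist}
Nx=\pm\sum_\gamma\lambda_\gamma\langle x,\gamma\rangle\gamma\,,\qquad
|\langle x,Nx\rangle|=\sum_\gamma\lambda_\gamma\langle x,\gamma\rangle^2\,,
\end{eqn}
with disjoint curves $\gamma$, numbers $\lambda_\gamma>0$, and a sign
independent of $g$.

By a \emph{$T$-lattice} we mean a free $\zz$-module of finite rank with a
positive definite quadratic form and an isometry $T$. If $M$ is an orthogonal
sum of modules $M_{\Phi_{15}}(g)$, we put:
\[
\Lambda(M)=M\cap N(M\otimes\qq)\,,\qquad\|Nx\|^2=|\langle x,Nx\rangle|\,.
\]
By (\ref{twist}) this is a $T$-lattice. It is additive in $M$, it does not see
the sign of $\langle\,,\rangle$, and its form is unchanged if $T$ is inverted.

By the theorem of Eichler and Kneser \cite{kneser}, a positive definite
lattice is the orthogonal sum of a unique set of indecomposable sublattices.
An isometry permutes them. Grouping them into orbits, we see that a
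$T$-lattice is in a unique way an orthogonal sum of indecomposable
$T$-lattices. The next lemma supplies many indecomposable ones.

\begin{lem}\label{many}
Fix $s\geq2$. Let $K\geq d\geq1$ be integers with $d+K\equiv15\pmod{15s}$. For
a tuple of integers $k\in[3K,4K]^s$ put:
\[
h_k(u,z)=(u-z^K)\prod_{i=1}^s\bigl((u-iz^{2K})^{15}-z^{15k_i}\bigr)\,.
\]
Let $g$ be the product of $z^dh_k$ and a unit. Then the $T$-lattice
$\Lambda_k=\Lambda(M_{\Phi_{15}}(g))$ does not depend on the unit. There is a
$c>0$, depending only on $s$, such that for large $K$ the $\Lambda_k$ include
at least $cK^s$ pairwise non-isomorphic indecomposable $T$-lattices.
\end{lem}
\begin{proof}
The minimal embedded resolution has a chain of curves $E(a)$,
$1\leq a\leq2K$, along which $\ord\,z=1$ and $\ord\,u=a$. From $E(2K)$ there
issue $s$ chains $E_i(a)$, $2K<a\leq k_i$, along which $\ord\,z=1$ and
$\ord(u-iz^{2K})=a$. The strict transform of $z=0$ meets $E(1)$, one reduced
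branch meets $E(K)$, and fifteen reduced branches meet each $E_i(k_i)$. The
multiplicity of $E(a)$ is $d+K+15sa$ for $K\leq a\leq2K$, and that of $E_i(a)$
is $d+K+30(s-1)K+15a$. Write $m_0$, $m$ and $m_i$ for the multiplicities of
$E(K)$, $E(2K)$ and $E_i(k_i)$.

The pieces of $F_g$ over $E(K)$ and over the $E_i(k_i)$ are connected and
reach the boundary of $F_g$. The piece over $E(2K)$ has $15$ components, which
do not reach it. Each of the $s+1$ chains joining $E(2K)$ to $E(K)$ or to an
$E_i(k_i)$ contributes $15$ annuli. Denote their cores by $\gamma_{ij}$, with
$0\leq i\leq s$ and $j\in\zz/15\zz$. We number and orient them so that
$\sum_i\gamma_{ij}$ is the boundary of the $j$-th component over $E(2K)$ and
$T\gamma_{ij}=\gamma_{i,j+1}$. All other annuli are parallel to the boundary,
and do not contribute to (\ref{twist}). Summing the twists along each chain,
we find that the coefficient of $\gamma_{ij}$ in (\ref{twist}) is:
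\[
\lambda_0=\frac1s\Bigl(\frac1{m_0}-\frac1m\Bigr)\quad\text{for }i=0\,,\qquad
\lambda_i=\frac1m-\frac1{m_i}\quad\text{for }1\leq i\leq s\,.
\]

Let $\CC$ be the union of the $\gamma_{ij}$. Their span in $\rH_1(F_g)$ is
saturated, because $\rH_1(F_g,\CC)$ is free. The relations among them are
generated by the $\sum_i\gamma_{ij}$. So the span is $A\otimes L$, with
$A=\zz[T]/(T^{15}-1)$ and $L=\zz^{s+1}/\zz(1,\ldots,1)$. Its intersection with
$M=M_{\Phi_{15}}(g)$ is $I\otimes L$, where $I\subset A$ is the kernel of
$\Phi_{15}(T)$.

By Poincar\'e duality the image of
$x\mapsto(\langle x,\gamma_{ij}\rangle)$ consists of the arrays whose row sums
and column sums are all zero. The image of $M\otimes\qq$ is therefore
$I_\qq\otimes L^\vee$, with $L^\vee=\{x\in\zz^{s+1}:\sum x_i=0\}$. Give $I$ the
form induced by the standard form on $A=\zz^{15}$, and let
$B_\lambda=\sum\lambda_ix_i^2$ on $L^\vee$. Then (\ref{twist}) shows that
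$N(M\otimes\qq)=I_\qq\otimes L$, and that:
\[
\Lambda_k=I\otimes(L,B_\lambda^{-1})\,,
\]
where $B_\lambda^{-1}$ is the dual form. This does not involve the unit. As
$s\geq2$, the form $B_\lambda$ determines $\lambda$, and $\lambda$ determines
$k$.

The numbers $K\lambda_i$ stay in a compact subset of $\rr_{>0}$ depending only
on $s$. Hence there is a finite set $\mathcal G$ of endomorphisms of
$I\otimes L$, depending only on $s$, that contains all isometries
$\Lambda_{k'}\to\Lambda_k$ and all orthogonal projections of a $\Lambda_k$
onto an orthogonal summand. In particular an isomorphism class contains
$\Lambda_k$ for at most $\#\mathcal G$ values of $k$.

If $\Lambda_k$ is decomposable, there is an idempotent $\pi\neq0,1$ in
$\mathcal G$ that commutes with $T$ and whose transpose is self-adjoint on
$I_\qq\otimes(L^\vee,B_\lambda)$. For given $\pi$ this is a homogeneous linear
condition on $\lambda\in\rr^{s+1}$. It cannot hold for all $\lambda$.
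Otherwise the transpose would preserve the radicals $I_\qq\otimes\ker x_i$ of
the forms $x_i^2$. These are $s+1$ hyperplanes in general position in a vector
space of dimension $s$ over the field $\qq[T]/(\Phi_{15})$, so the transpose
would be a scalar, and $\pi$ would be $0$ or $1$. Now $\lambda_0$ is nonzero
and independent of $k$, and $\lambda_i$ is an injective function of $k_i$ for
$i\geq1$. So the condition holds for at most $(K+1)^{s-1}$ of the $(K+1)^s$
tuples $k$. The lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{upper}}\label{sec3}

Let $\mu(f)=\mu$ and $\nu(f)=\nu$. We have $\nu\leq\mu$ by (\ref{logconvex}).
Choose coordinates $(x,t)$ such that $f(\cdot,0)$ has Milnor number $\nu$. By
Lemma~\ref{slices} and versality, a coordinate change that preserves $t$
brings $f$ to the form:
\[
f(x,t)=g_t(x)\,,
\]
where $t\mapsto g_t$ is a holomorphic arc in one of the spaces $S$. By finite
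determinacy we may truncate the arc, and assume that $f$ is a polynomial.

We first express the topological type as a homotopy class. For each small
$\varepsilon>0$ there is a $\delta>0$ such that $(g_t,\varepsilon)\in U$ for
$|t|\leq\delta$ and $(g_t,\varepsilon)\in U^\circ$ for $0<|t|\leq\delta$. This
condition is semi-algebraic in $(\varepsilon,\delta)$. So there is an integer
$a\geq1$ such that it holds with $\delta=\varepsilon^a$ for all small
$\varepsilon$. Apply Hardt's triviality theorem \cite[Theorem 9.3.2]{bcr} to
the function $\max(|x|^a,|t|)$ and the subset $f^{-1}(0)$. It shows that for
small $\varepsilon$ the germ $(\cc^n,f^{-1}(0),0)$ is homeomorphic to the germ
of the cone over $(\partial(B\times D),K_u)$, where
$u(t)=(g_{\delta t},\varepsilon)$ and $\delta=\varepsilon^a$. Decreasing
$\delta$ does not change the homotopy class of $u$. By Lemma~\ref{isotopy} it
is therefore enough to bound, for each $S$, the number of homotopy classes of
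maps $u\colon(D,\partial D)\to(U,U^\circ)$ that arise in this way.

Write the critical values as $c_i(t)=a_it^{\rho_i}+\cdots$ with $a_i\neq0$,
using positive real powers of $t$ on the positive real axis. Since
$\rho_i>0$, after a rotation of the coordinate $t$ no $a_i$ is a positive real
number. Let $q_1<\cdots<q_l$ be the distinct values of the $\rho_i$, and put
$q_0=0$. We have $l\leq\nu$. The $q_j$ have denominators at most $\nu$, and
they are at most $2\mu$ by (\ref{polar}). So there are at most
$(2\mu^3+1)^\nu$ possibilities for $q=(q_1,\ldots,q_l)$.

Fix a small $\varepsilon$. Choose $r_0>0$, and then $\delta>0$, so small that
$(g_t-c,\varepsilon)\in U$ on the bidisc:
\[
W=\{(t,c):\ |t|\leq\delta,\ |c|\leq r_0\}\,,
\]
and that for $|t|\leq\delta$ the critical values of $g_t$ on the ball
$|x|\leq\varepsilon$ are the $c_i(t)$, all of modulus less than $r_0$. Let
$\Delta\subset W$ be the union of the graphs of the $c_i$. Then
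$(t,c)\mapsto(g_t-c,\varepsilon)$ is a map of pairs
$(W,W-\Delta)\to(U,U^\circ)$, and $u$ is its restriction to the disc $c=0$.

Put $r_j=\delta^{(q_j+q_{j+1})/2}$ for $0<j<l$, and $r_l=0$. For
$\theta\in[0,2\pi]$ we define a path $\sigma_\theta$ from $r_0$ to $0$ in the
$c$-plane. For $j=1,\ldots,l$ in turn, it follows the circle $|c|=r_{j-1}$
while the argument increases from $q_{j-1}\theta$ to $q_j\theta$, and then the
ray of argument $q_j\theta$ down to the radius $r_j$.

Let $t=\delta e^{i\theta}$ and $\rho_i=q_j$. As $\delta\to0$, the ratio of
$c_i(t)$ to $a_i\delta^{q_j}e^{iq_j\theta}$ tends to $1$, uniformly in
$\theta$. So for small $\delta$ the value $c_i(t)$ lies in the annulus
$r_j<|c|<r_{j-1}$, and not on the ray of argument $q_j\theta$. Hence the
square $(\theta,s)\mapsto(\delta e^{i\theta},\sigma_\theta(s))$ misses
$\Delta$.

The four sides of this square are the circles $|t|=\delta$ at $c=0$ and at
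$c=r_0$, and the paths $\sigma_0$ and $\sigma_{2\pi}$ at $t=\delta$. The circle
at $c=r_0$ bounds a disc in $W-\Delta$. So the circle at $c=0$ is homotopic in
$W-\Delta$ to the loop:
\[
\omega_{q,r}=\sigma_0^{-1}\sigma_{2\pi}
\]
in the line $t=\delta$. As $W$ is convex, this homotopy extends to the discs
that the two loops bound. We conclude that $u$ is homotopic to the composite
of the cone on $\omega_{q,r}$, with vertex $0$, and the map
$c\mapsto(g_\delta-c,\varepsilon)$. This composite depends only on $q$ and on
the tuple $(g_\delta,\varepsilon,r_0,\ldots,r_{l-1})$.

For given $S$ and $q$, let $\Omega$ be the set of all
$(g,\varepsilon,r_0,\ldots,r_{l-1})\in S\times\rr^{l+1}$ such that:
\begin{itemize}
\item $\varepsilon>0$ and $r_0>\cdots>r_{l-1}>0$;
\item $(g-c,\varepsilon)\in U$ whenever $|c|\leq r_0$;
\item $(g-c,\varepsilon)\in U^\circ$ whenever $c$ lies on $\omega_{q,r}$.
\end{itemize}
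The same recipe attaches to each point of $\Omega$ a map
$(D,\partial D)\to(U,U^\circ)$, which varies continuously with the point. Its
homotopy class is thus constant on each path component of $\Omega$.

The ambient space $S\times\rr^{l+1}$ has real dimension $O(\nu)$. The
complement of $\Omega$ is the projection of a semi-algebraic set that involves
the $2n$ additional real variables $(x,c)$. Indeed, the second condition fails
when there are $x$ and $|c|\leq r_0$ with $|x|=\varepsilon$, $g(x)=c$, and the
conjugate of the gradient of $g$ at $x$ a complex multiple of $x$. The third
condition involves in addition the equations of a critical point and the
description of $\omega_{q,r}$. This loop is a union of $O(l)$ arcs and
segments whose angles are fixed by $q$. In all we use $O(\nu)$ polynomials of
degree $O(\nu)$. By Lemma~\ref{count} the set $\Omega$ has at most
$(2\nu)^{C'\nu}$ connected components, with $C'$ depending only on $n$. They
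are path connected, being semi-algebraic.

Summing over $S$ and $q$, the number of topological types is at most:
\[
(\nu+2)^{n-1}\,(2\mu^3+1)^\nu\,(2\nu)^{C'\nu}\leq(2\mu)^{C\nu}\,.
\]
This proves Theorem~\ref{upper}.

\section{Proof of Theorem~\ref{main}}\label{sec4}

The upper bound follows by summing Theorem~\ref{upper} over the values of
$\nu$ allowed by (\ref{logconvex}). We prove the lower bound. All constants
depend only on $n$.

Put $s=n+1$ and $b=15s+1$, and let $d=2^jb$ with $j$ large. Then $d$ is even
and prime to $15$. Let $K$ be the least integer with $K\geq nd$ and
$d+K\equiv15\pmod{15s}$. Put:
\[
R(X)=\prod_{a=1}^{d/b}(X-a)\,,\qquad Q(Y)=\prod_{a=1}^{d/2}(Y-a)\,.
\]
Let $\Sigma$ be the grid of points $p=(a,\alpha)$ with
$a\in\{1,\ldots,d/b\}$ and $\alpha\in\{1,\ldots,d/2\}^{n-2}$. It has
$P=(d/b)(d/2)^{n-2}$ points. For $n=2$ there is a single, empty, $\alpha$.

Suppose given, for each $p\in\Sigma$, a polynomial $h_p(u,z)$ that is monic of
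degree $b$ in $u$, is congruent to $u^b$ modulo $z^K$, and has nonzero
discriminant with respect to $u$. Let $\delta_p$ be the order of this
discriminant at $z=0$. Put:
\[
G_\alpha(X,z)=\prod_ah_{(a,\alpha)}(X-a,z)\,,
\]
so that $G_\alpha\equiv R^b$ modulo $z^K$. By Hermite interpolation in each
variable there are polynomials $\ell_\alpha(Y_1,\ldots,Y_{n-2})$, of degree at
most $(n-2)d$, such that $\ell_\alpha$ is $1$ at $\alpha$, is $0$ at the other
$\alpha'$, and has zero differential at all these points. Choose
$\kappa_1,\ldots,\kappa_{n-2}\in\cc$ algebraically independent over $\qq$, and
define:
\[
G(X,Y,z)=R(X)^b+\sum_i\kappa_iQ(Y_i)^2
+\sum_\alpha\ell_\alpha(Y)\bigl(G_\alpha(X,z)-R(X)^b\bigr)\,,
\]
\[
f(x,y,z)=z^d\,G(x/z,y/z,z)\,.
\]
The last sum in $G$ is divisible by $z^K$ and has degree at most
$(n-1)d\leq K$ in $(X,Y)$. So $f$ is a polynomial, with initial form
$H=z^dG(x/z,y/z,0)$ of degree $d$.

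\begin{lem}\label{assemble}
The germ $f$ has an isolated critical point, and
$\mu(f)=(d-1)^n+\sum_p\delta_p$. Up to a sign of the form we have:
\[
M_\Phi(f)^\flat\cong\bigoplus_{p\in\Sigma}M_{\Phi_{15}}(g_p)\,,
\]
where $g_p$ is the product of $z^dh_p(u,z)$ and a unit.
\end{lem}
\begin{proof}
On $z=0$ both $f$ and $H$ restrict to $x^d+\sum\kappa_iy_i^d$. The critical
values of $R^b$ and $Q^2$ are algebraic numbers. By the choice of the
$\kappa_i$, a critical point of $G(\cdot,\cdot,0)$ therefore has value $0$ if
and only if it lies in $\Sigma$. Near $(p,0)$, with $p=(a,\alpha)$, the
function $G-G_\alpha$ vanishes to second order along $Y=\alpha$, with
nondegenerate Hessian in $Y$. The Morse lemma with parameters gives local
coordinates $(X,V,z)$ in which:
\begin{eqn}\label{local}
G=G_\alpha(X,z)+V_1^2+\cdots+V_{n-2}^2\,.
\end{eqn}
Here $G_\alpha$ is a unit times $h_p(X-a,z)$.

We apply (\ref{polar}) with $t=z$ and $\nu=(d-1)^{n-1}$. The polynomial
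$G(\cdot,\cdot,0)$ has $\nu$ critical points, counted with multiplicity. So the
$c_i(z)$ are $z^d$ times the critical values of $G(\cdot,\cdot,z)$ near these
points. Away from $\Sigma$ the latter have order $0$. By (\ref{local}), those
near $p$ have orders adding up to the intersection number of $h_p$ and
$\partial h_p/\partial u$, which is $\delta_p$. Hence the critical point of
$f$ is isolated and $\mu(f)+\nu=d\nu+\sum\delta_p$, as claimed.

The same computation shows that the germ $g_\alpha=z^dG_\alpha(x/z,z)$ in two
variables has an isolated critical point. Let
$\wt g_\alpha=g_\alpha+\sum v_i^2$. Apply Lemma~\ref{localise} to $f$, with
all weights equal to $1$, and to each $\wt g_\alpha$, with weight $1$ for $x$
and $z$ and weight $d/2$ for the $v_i$. By (\ref{local}), the local germ at
$(a,\alpha)$ for $f$ is the local germ at $(a,0)$ for $\wt g_\alpha$: both are
$z^d(G_\alpha+\sum V_i^2)$. Thus:
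\[
M_\Phi(f)\cong\bigoplus_\alpha M_\Phi(\wt g_\alpha)\,.
\]
By Lemma~\ref{stabilise} we get
$M_\Phi(f)^\flat\cong\bigoplus_\alpha M_{\Phi_{15}}(g_\alpha)$, up to sign.
Finally apply Lemma~\ref{localise} to each $g_\alpha$. Its local germs are the
$g_p$.
\end{proof}

By Lemma~\ref{many} there is a set $\mathcal K$ of at least $cK^s$ tuples $k$
whose $T$-lattices $\Lambda_k$ are indecomposable and pairwise non-isomorphic.
The polynomials $h_k$ satisfy the conditions imposed on the $h_p$, and their
discriminants have order at most $4Kb(b-1)$.

Single out a point $p_0\in\Sigma$. Given a multiset of $P-1$ elements of
$\mathcal K$, distribute the corresponding $h_k$ in any way over the other
points of $\Sigma$. Since $K^s/P\geq d^2$, the number of such multisets is,
for large $d$, at least:
\[
\frac{(\#\mathcal K)^{P-1}}{(P-1)!}\geq
\Bigl(\frac{cK^s}{P}\Bigr)^{P-1}\geq d^{P-1}\,.
\]
For each of them the integer $(d-1)^n+\sum_{p\neq p_0}\delta_p$ lies between
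$1$ and $C_1d^n$. We keep at least $d^{P-1}/(C_1d^n)$ multisets for which this
integer takes a common value.

The point $p_0$ serves to adjust the Milnor number. For an integer $e>2K$
take:
\[
h_{p_0}=(u^2-z^e)\prod_{i=1}^{b-2}(u-iz^K)\,,\qquad
\delta_{p_0}=e+K(b(b-1)-2)\,.
\]
There is a constant $C_2$ such that, for any $\mu\geq C_2d^n$, one value of
$e$ gives $\mu(f)=\mu$ for all the multisets that we kept. For these germs
Lemma~\ref{assemble} gives:
\[
\Lambda(M_\Phi(f)^\flat)\cong\Lambda_0\oplus
\bigoplus_{p\neq p_0}\Lambda_{k_p}\,.
\]
The summand $\Lambda_0$ comes from $p_0$. It is the same for all of them,
because the description of the monodromy by a resolution does not involve the
unit in $g_{p_0}$. By the uniqueness of the decomposition into indecomposable
$T$-lattices, different multisets give non-isomorphic $T$-lattices. By
(\ref{invariance}), the topological type of $f$ determines this $T$-lattice up
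to inverting $T$. Therefore:
\[
\tau_n(\mu)\geq\frac{d^{P-1}}{2C_1d^n}\qquad
\text{for all }\mu\geq C_2d^n\,.
\]

Given a large $\mu$, take the largest $d=2^jb$ with $C_2d^n\leq\mu$. Then $d$
is at least a constant times $\mu^{1/n}$, and $P$ is a constant times
$d^{n-1}$. So $\log\tau_n(\mu)$ is at least a positive constant times
$\mu^{1-1/n}\log\mu$. This proves Theorem~\ref{main}.

\section{The $\mu$-constant stratum}\label{sec5}

One can also count singularities up to deformation. Let $\sigma_n(\mu)$ be the
number of connected components of the set of $(\mu+1)$-jets of germs with
Milnor number $\mu$. In a family with constant Milnor number, the Milnor fibre
of a nearby member embeds in that of the central member, and the embedding is
an isomorphism on homology that commutes with the monodromy \cite{lr}. This
holds for every $n$. So $M_\Phi(f)$ is constant on each component, and
Section~\ref{sec4} shows that the lower bound of Theorem~\ref{main} holds for
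$\sigma_n(\mu)$ too.

Our proof of the upper bound does not carry over. A path in the set $\Omega$
of Section~\ref{sec3} gives an isotopy of links, but it need not come from a
family of holomorphic germs. We expect nevertheless that the order of growth
is the same.

\begin{conj}\label{conj}
For every $n\geq2$ there is a constant $C$ such that
$\log\sigma_n(\mu)\leq C\mu^{1-1/n}\log\mu$ for all $\mu\geq2$.
\end{conj}

For $n=2$ this follows from Theorem~\ref{main}, because plane curve germs with
the same topological type can be joined by an equisingular family. We do not
know, for any $n$, whether $\log\tau_n(\mu)/(\mu^{1-1/n}\log\mu)$ has a limit.

\begin{thebibliography}{99}

\bibitem{quadratic} L. Alan\'is-L\'opez, E. Artal Bartolo, C. Bonatti,
X. G\'omez-Mont, M. Gonz\'alez Villa and P. Portilla Cuadrado, \emph{On a
quadratic form associated with a surface automorphism and its applications to
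singularity theory}, arXiv:2011.12332.

\bibitem{arnold} V. I. Arnold, \emph{Statistics of integral convex polygons},
Funct. Anal. Appl. 14 (1980).

\bibitem{agv} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko,
\emph{Singularities of differentiable maps}, Vols. I and II, Birkh\"auser,
1985 and 1988.

\bibitem{bv} I. B\'ar\'any and A. M. Vershik, \emph{On the number of convex
lattice polytopes}, Geom. Funct. Anal. 2 (1992).

\bibitem{bpr} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in real
algebraic geometry}, second edition, Springer, 2006.

\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic
geometry}, Springer, 1998.

\bibitem{bm} D. W. Boyd and H. L. Montgomery, \emph{Cyclotomic partitions},
in: Number theory (Banff, 1988), de Gruyter, 1990.

\bibitem{dbm} Ph. Du Bois and F. Michel, \emph{The integral Seifert form does
not determine the topology of plane curve germs}, J. Algebraic Geom. 3 (1994).

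\bibitem{en} D. Eisenbud and W. Neumann, \emph{Three-dimensional link theory
and invariants of plane curve singularities}, Ann. of Math. Studies 110,
Princeton University Press, 1985.

\bibitem{fukuda} T. Fukuda, \emph{Types topologiques des polyn\^omes}, Publ.
Math. IH\'ES 46 (1976).

\bibitem{gabrielov} A. M. Gabrielov, \emph{Polar curves and intersection
matrices of singularities}, Invent. Math. 54 (1979).

\bibitem{hs} J. Heintz and C. P. Schnorr, \emph{Testing polynomials which are
easy to compute}, Proc. 12th ACM Symposium on Theory of Computing, 1980.

\bibitem{kneser} M. Kneser, \emph{Zur Theorie der Kristallgitter}, Math. Ann.
127 (1954).

\bibitem{le} L\^e D\~ung Tr\'ang, \emph{La monodromie n'a pas de points
fixes}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 22 (1975).

\bibitem{lr} L\^e D\~ung Tr\'ang and C. P. Ramanujam, \emph{The invariance of
Milnor's number implies the invariance of the topological type}, Amer. J.
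Math. 98 (1976).

\bibitem{luengo} I. Luengo, \emph{The $\mu$-constant stratum is not smooth},
Invent. Math. 90 (1987).

\bibitem{saeki} O. Saeki, \emph{Topological types of complex isolated
hypersurface singularities}, Kodai Math. J. 12 (1989), 23--29.

\bibitem{siersma} D. Siersma, \emph{The monodromy of a series of hypersurface
singularities}, Comment. Math. Helv. 65 (1990).

\bibitem{teissier} B. Teissier, \emph{Cycles \'evanescents, sections planes et
conditions de Whitney}, Ast\'erisque 7--8 (1973).

\bibitem{minkowski} B. Teissier, \emph{Sur une in\'egalit\'e \`a la Minkowski
pour les multiplicit\'es}, appendix to a paper of D. Eisenbud and
H. I. Levine, Ann. of Math. 106 (1977).

\end{thebibliography}

\end{document}
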